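\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}

\begin{document}

\title[Homotopy Sheaves of \'Etale Motivic Spaces]{Homotopy Sheaves of \'Etale Motivic Spaces and a Question of Asok and Morel}
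\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove the \'etale counterpart of Morel's theorem on the homotopy sheaves of motivic spaces. Let $k$ be a perfect field of finite virtual cohomological dimension, and let $X$ be a pointed, hypercomplete, $\bA^1$-invariant \'etale sheaf of spaces on smooth $k$-schemes. We show that $\pi_1X$ is strongly $\bA^1$-invariant for the \'etale topology, as Asok and Morel expected, and that the higher homotopy sheaves are strictly $\bA^1$-invariant. We assume no connectivity or nilpotence, and no prime is inverted or completed. If $X$ is truncated, then $k$ may be any perfect field.

We then deduce the unstable \'etale connectivity theorem and determine which $\bA^1$-invariant group objects have $\bA^1$-invariant deloopings, a problem raised by Carchedi and Elmanto. The Nisnevich criterion remains valid exactly in characteristic zero. Finally, we use the Sullivan conjecture to show that, in positive characteristic, the main theorem is false without hypercompleteness.
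\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection*{Motivation}

Most computations in unstable motivic homotopy theory pass through a Postnikov tower. They are possible because of a theorem of Morel \cite{morel-book}: over a perfect field, the fundamental sheaf of a pointed motivic space is \emph{strongly} $\bA^1$-invariant, and its higher homotopy sheaves are \emph{strictly} $\bA^1$-invariant. The first condition says that $H^0$ and $H^1$ with coefficients in the sheaf are $\bA^1$-invariant, and the second says the same of all $H^i$. The connectivity theorem, covering space theory and obstruction theory are all built on this result.

Morel's theorem concerns the Nisnevich topology. Its \'etale version is what one needs in order to study \'etale realization by the same methods. For instance, the target of the relative \'etale realization of Carchedi and Elmanto \cite{CE} consists of pro-objects in $\bA^1$-invariant \'etale sheaves. In \cite[\S4.3.4]{CE} they build such sheaves out of strongly and strictly invariant homotopy sheaves, and they record two open problems about the converse:
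\begin{enumerate}
\item Is the fundamental sheaf of an $\bA^1$-invariant \'etale sheaf of spaces strongly $\bA^1$-invariant for the \'etale topology? Asok and Morel expected that it is \cite[Remark 5.1.6]{AM}.
\item Does $\pi_0$ of an $\bA^1$-invariant group object decide whether its \'etale deloopings are $\bA^1$-invariant? This is so in the Nisnevich topology \cite[Theorem 3.1.12]{EHKSY}.
\end{enumerate}
Neither follows by sheafifying Morel's theorem, since \'etale sheafification does not preserve $\bA^1$-invariance. In characteristic $p$, the Nisnevich classifying space of $\bZ/p$ is already an example.

\subsubsection*{What is proved here?}

Let $k$ be a perfect field of exponential characteristic $p$. By an \emph{\'etale motivic space} we mean an $\bA^1$-invariant \'etale sheaf of spaces on the category $\Sm_k$ of smooth $k$-schemes. We say that $k$ has \emph{finite virtual cohomological dimension} if some finite extension of $k$ has finite cohomological dimension. Algebraically closed fields, real closed fields, finite fields, $p$-adic fields and finitely generated extensions of $\bQ$ are examples.

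\begin{theorem}\label{thm:main}
Let $X$ be a pointed \'etale motivic space over a perfect field $k$. Suppose either that $X$ is truncated, or that $X$ is hypercomplete and $k$ has finite virtual cohomological dimension. Then:
\begin{enumerate}
\item $\pi_1X$ is strongly $\bA^1$-invariant for the \'etale topology.
\item For $n\geq2$, $\pi_nX$ is strictly $\bA^1$-invariant for the \'etale topology.
\item For $n\geq 2$, the sheaves $(\pi_nX)_{\tors}$ and $\pi_nX\otimes\bQ/\bZ$ are pulled back from the small \'etale site of $k$, and they have no $p$-torsion.
\end{enumerate}
\end{theorem}

The main assertion is (1); its proof uses (2) and (3). Asok and Morel work with stalkwise weak equivalences, hence with hypercomplete sheaves, so (1) confirms their expectation over all the fields listed above. Part (3) says that, up to their rationalizations, the higher homotopy sheaves are made of the Galois modules on which the realization of \cite{CE} is evaluated.

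\subsubsection*{Postnikov towers and deloopings}

The basic tools of Morel's theory now become available in the \'etale topology. Write $\LL$ for the $\bA^1$-localization of hypercomplete \'etale sheaves.

\begin{theorem}\label{thm:postnikov}
Let $k$ be perfect of finite virtual cohomological dimension, and let $X$ be a pointed, connected, hypercomplete \'etale sheaf on $\Sm_k$.
\begin{enumerate}
\item $X$ is $\bA^1$-invariant if and only if $\pi_1X$ is strongly $\bA^1$-invariant and $\pi_nX$ is strictly $\bA^1$-invariant for $n\geq2$. In that case all truncations and connective covers of $X$ are $\bA^1$-invariant.
\item If $X$ is $n$-connected, then so is $\LL X$.
\end{enumerate}
\end{theorem}

The answer to the second problem depends on the characteristic.

\begin{theorem}\label{thm:deloop}
Let $k$ be as in Theorem~\ref{thm:postnikov}, and let $M$ be a grouplike $\mathcal E_1$-monoid in hypercomplete \'etale motivic spaces. Then its hypercomplete \'etale delooping $\B M$ is $\bA^1$-invariant if and only if $\pi_0M$ is strongly $\bA^1$-invariant and $\pi_1M$ is a sheaf of $\bZ[1/p]$-modules. If $M$ is an $\mathcal E_\infty$-monoid, then all $\B^nM$ are $\bA^1$-invariant if and only if, in addition, $\pi_0M$ is a sheaf of $\bZ[1/p]$-modules.
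\end{theorem}

For $p>1$ the condition on $\pi_1M$ cannot be omitted (Example~\ref{ex:gm}).

\subsubsection*{The role of the hypotheses}

The sheaves in \cite{CE} are not required to be hypercomplete. In that generality the first problem has a negative answer.

\begin{theorem}\label{thm:counter}
Over any field, the constant \'etale sheaf on a finite CW complex is $\bA^1$-invariant. In particular, in positive characteristic there is a pointed connected \'etale motivic space whose fundamental sheaf is not strongly $\bA^1$-invariant.
\end{theorem}

Three cases are not settled here: imperfect base fields, untruncated hypercomplete sheaves over fields of infinite virtual cohomological dimension, and non-hypercomplete sheaves in characteristic zero. We also do not address the $K$-theoretic part of \cite{CE}.

\subsubsection*{The landscape of invariance and rigidity theorems}

We list the closest earlier results and the ideas that we borrow.
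\begin{enumerate}
\item For \'etale sheaves \emph{with transfers}, strict invariance away from $p$ follows from Voevodsky's theory and the rigidity theorem of Suslin and Voevodsky \cite{SV}; see \cite[Lemma 4.3.7]{AM}. We use the same separation into rational and torsion parts. Unstable homotopy sheaves do not come with Voevodsky transfers.
\item Rigidity for \'etale motives is due to Ayoub \cite{ayoub} and Cisinski--D\'eglise \cite{CD}. For $\ell$-complete \'etale motivic spectra it is due to Bachmann \cite{bachmann} and Bachmann--Hoyois \cite{BH}. The use of the Artin--Schreier covering to exclude $p$-torsion is familiar from this literature.
\item The closest work is that of Mattis \cite{mattis}. He proves unstable rigidity for a class of $\ell$-complete \'etale motivic spaces. Over a perfect field, under a bound on cohomological dimension, it contains the $\ell$-completions of the $4$-connective ones. He deduces a weak form of the statement that strong invariance implies strict invariance. Theorem~\ref{thm:main} needs neither connectivity nor completion, and Theorem~\ref{thm:strong-strict} gives the sharp form of that implication.
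\item We use Morel's Nisnevich theorems for the rational part. The argument with curves and Picard groups in Lemma~\ref{lem:suslin} is Suslin's \cite{suslin}. The formal deductions in Section~\ref{sec:applications} follow their Nisnevich models in \cite{morel-book} and \cite{bachmann-notes}.
\item Theorem~\ref{thm:counter} rests on Miller's theorem \cite{miller}. The idea of using it to exhibit a failure of hypercompleteness appears in an example of Wieland \cite[Warning 7.2.2.31]{htt}.
\end{enumerate}

\subsection*{Overview}

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:rigidity} we prove a rigidity statement whose hypotheses involve only $H^0$ and $H^1$ of the affine line over separably closed fields. The point is that pullback along a Kummer covering of $\bP^1$ is both injective and a norm. Section~\ref{sec:main} proves Theorem~\ref{thm:main}. The affine line has cohomological dimension at most two, which is small enough to check those hypotheses for the higher homotopy sheaves. An induction on dimension then passes from fields to local rings. For the fundamental sheaf, a second induction shows that a $\pi_1X$-torsor on an affine line lifts to $X$, and is therefore trivial. Section~\ref{sec:applications} proves the other three theorems.

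\subsection*{Conventions}

We use the language of \cite{htt}.
\begin{enumerate}
\item The field $k$ is perfect, except in \S\ref{subsec:counter}. When $p=1$, statements about $p$-torsion are empty. The letter $\ell$ denotes a prime different from $p$.
\item Schemes in $\Sm_k$ are separated and of finite type. Sheaves, homotopy sheaves, cohomology, torsors and classifying spaces are \'etale unless we say otherwise.
\item We abbreviate ``$\bA^1$-invariant'' to ``invariant''. A sheaf of groups $G$ is \emph{strongly invariant} if $\B G$ is invariant. An abelian sheaf $A$ is \emph{strictly invariant} if every $K(A,n)$ is invariant.
\item For pointed $X$, the fiber of $X\to\tau_{\leq m-1}X$ is denoted by $\tau_{\geq m}X$.
\item For an abelian sheaf $A$ we put $\overline A=A/A_{\tors}$, $A_\bQ=A\otimes\bQ$ and $T(A)=A\otimes\bQ/\bZ$. There are exact sequences
\begin{equation}\label{eq:devissage}
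0\to A_{\tors}\to A\to\overline A\to0,\qquad 0\to\overline A\to A_\bQ\to T(A)\to0 .
\end{equation}
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Essentially smooth schemes}

A Noetherian $k$-scheme is \emph{essentially smooth} if it is a cofiltered limit of smooth $k$-schemes along affine \'etale maps. We evaluate presheaves on such schemes by taking the corresponding colimit. This is functorial for all $k$-morphisms. A truncated sheaf on $\Sm_k$ thereby restricts to a sheaf on the small \'etale site of every essentially smooth scheme. Restriction is exact, and cohomology commutes with these limits \cite[VII, \S5]{SGA4}. In particular, every $k$-morphism of essentially smooth schemes induces a pullback on cohomology, with or without supports.

\begin{definition}
A \emph{strictly local ring} is the strict henselization of a smooth $k$-scheme at a point. A \emph{geometric field} is a strictly local ring of dimension zero, that is, a separable closure of a finitely generated extension of $k$.
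\end{definition}

The stalks of a sheaf are its values on strictly local rings. From now on $R$ denotes a strictly local ring and $F$ a geometric field.

\begin{lemma}\label{lem:coordinates}
If $R$ has dimension $c$ and residue field $F$, then $R$ is isomorphic as a $k$-algebra to the henselization of $\bA^c_F$ at the origin.
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $U$ at $x$. Since $k$ is perfect, $k(x)$ has a separating transcendence basis. Lift it to functions $y_1,\dots,y_d$, and choose a regular system of parameters $t_1,\dots,t_c$ at $x$. The map $(y,t)$ to $\bA^{d+c}_k$ is \'etale at $x$, and it sends $x$ to the origin of $\bA^c_{k(y)}$.
\end{proof}

\subsection{Cohomological dimension and Postnikov towers}

We use the following standard facts.
\begin{itemize}
\item[(C1)] A sheaf of $\bQ$-vector spaces has the same \'etale and Nisnevich cohomology \cite[Proposition 14.23]{MVW}. Its cohomology therefore vanishes above the Krull dimension. On a henselian local scheme, the higher cohomology of any abelian sheaf is torsion.
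\item[(C2)] Torsion sheaves on $\bA^1_F$ have no cohomology in degrees $\geq2$ \cite[X, \S5 and XIV, \S3]{SGA4}. By (C1) and \eqref{eq:devissage}, arbitrary abelian sheaves on $\bA^1_F$ have none in degrees $\geq3$.
\item[(C3)] If $k$ has finite cohomological dimension, then the cohomological dimension of a smooth $k$-scheme is bounded in terms of $k$ and its dimension. For torsion sheaves see \cite[X, \S\S4--5]{SGA4}. The case of all abelian sheaves follows as in (C2).
\item[(C4)] A constant torsion sheaf without $p$-torsion is strictly invariant \cite[XV, Corollaire 2.2]{SGA4}.
\end{itemize}

Let $Z$ be a sheaf of spaces, let $m\geq2$, and let $s$ be a section of $\tau_{\leq m-1}Z$ over $U$. The local lifts of $s$ to $\tau_{\leq m}Z$ form an $m$-gerbe, banded by an abelian sheaf $\pi_m^s$ on the small \'etale site of $U$. The obstruction to a global lift lies in $H^{m+1}(U,\pi_m^s)$. If it vanishes, the space of lifts has $j$-th homotopy group $H^{m-j}(U,\pi^s_m)$ \cite[\S7.2.2]{htt}. When $Z$ is pointed and connected, $s$ determines a $\pi_1Z$-torsor $P$, and $\pi_m^s$ is the twist $(\pi_mZ)^P$ of $\pi_mZ$ by $P$.

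Suppose that $k$ has finite cohomological dimension and that $Z$ is hypercomplete. By (C3) and \cite[\S2, Theorem 1.37]{MV}, $Z$ is the limit of its Postnikov tower. The bound in (C3) is uniform along the systems that define essentially smooth schemes. Hence, for every essentially smooth $U$,
\begin{equation}\label{eq:convergence}
\text{the connectivity of } Z(U)\to(\tau_{\leq m}Z)(U)\text{ tends to }\infty\text{ with }m.
\end{equation}
Convergence of the Postnikov tower is an \'etale local statement, so it also holds when $k$ has finite virtual cohomological dimension.

\subsection{Invariant sheaves}

\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item A subsheaf of an invariant sheaf is invariant.
\item A truncated sheaf $Z$ is invariant if and only if $Z(R)\to Z(\bA^1_R)$ is an equivalence for every $R$.
\item In a fiber sequence of pointed sheaves with connected base, if the base and the fiber are invariant, then so is the total space.
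\end{enumerate}
\end{lemma}

\begin{proof}
For (1), a section of the subsheaf over $\bA^1_U$ is equivalent to the pullback of its restriction to the zero section, and this restriction lies in the subsheaf. For (2), test the map of truncated sheaves $Z\to Z(\bA^1\times-)$ on stalks. For (3), the functor $Z\mapsto Z(\bA^1\times-)$ preserves fiber sequences, and a map over a pointed connected base is an equivalence if it is one on the fiber \cite[Lemma 6.2.3.16]{htt}.
\end{proof}

Here is what we need from the Nisnevich theory.

\begin{theorem}[Morel]\label{thm:morel}
In the Nisnevich topology over a perfect field:
\begin{enumerate}
\item The sheaves $\pi_n^{\Nis}$, $n\geq2$, of a pointed invariant sheaf of spaces are strictly invariant \cite[Theorem 1.9]{morel-book}.
\item A strongly invariant abelian sheaf is strictly invariant \cite[Theorem 5.46]{morel-book}.
\item The sections of a strictly invariant sheaf over a smooth scheme do not change when a closed subset of codimension $\geq2$ is removed \cite[Lemma 6.4.4]{morel-conn}.
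\end{enumerate}
\end{theorem}

See \cite{bachmann-notes} for another account of (1) and (2).

\section{Rigidity over Separably Closed Fields}\label{sec:rigidity}

In this section $k$ is algebraically closed.

\begin{definition}
An abelian sheaf $A$ on $\Sm_k$ is \emph{acyclic} if $A(F)\to A(\bA^1_F)$ is bijective and $H^1(\bA^1_F,A)=0$ for every $F$.

A torsion abelian sheaf $M$ is \emph{$c$-constant} if $M(k)$ has no $p$-torsion and $M(k)\to M(R)$ is bijective whenever $\dim R\leq c$.
\end{definition}

\begin{lemma}\label{lem:acyclic}
Suppose that $A_\bQ$ is acyclic and that $H^1(\bA^1_F,A)=0$ for every $F$. Then $\overline A$ is acyclic and $T(A)(F)=T(A)(\bA^1_F)$. If $A$ is acyclic, then so is $A_{\tors}$.
\end{lemma}

\begin{proof}
Sections of $\overline A\subset A_\bQ$ over $\bA^1_F$ are constant. The group $H^1(\bA^1_F,\overline A)$ vanishes because $H^1(\bA^1_F,A)$ and $H^2(\bA^1_F,A_{\tors})$ do. Thus $\overline A$ is acyclic, and $T(A)(\bA^1_F)=A_\bQ(F)/\overline A(F)$. Finally, $A(\bA^1_F)$ surjects onto $\overline A(\bA^1_F)=\overline A(F)$, so $H^1(\bA^1_F,A_{\tors})=0$.
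\end{proof}

\subsection{Kummer and Artin--Schreier coverings}

\begin{lemma}\label{lem:kummer}
Let $A$ be acyclic, let $N$ be prime to $p$, and let $\varphi(t)=t^N$. Then the endomorphism $\varphi^*$ of
\[
H:=A(\bG_{m,F})/A(F)
\]
is injective, and it equals $N\cdot u$ for an automorphism $u$ of $H$.
\end{lemma}

\begin{proof}
Since $\varphi$ is an \'etale covering of $\bG_m$, a section with constant pullback is constant. This gives injectivity.

For $x\in\bP^1(F)$ the complement of $x$ is an affine line. By acyclicity and the localization sequence, the map $H^1_x(\bP^1_F,A)\to H^1(\bP^1_F,A)$ is bijective. Taking $x=0$, we get isomorphisms
\[
H\cong H^1_0(\bA^1_F,A)\cong H^1_0(\bP^1_F,A)\cong H^1(\bP^1_F,A)
\]
which commute with $\varphi^*$.

Now compute $\varphi^*$ using supports at $x=1$. It is induced by
\[
\varphi^*:H^1_1(\bP^1_F,A)\longrightarrow\bigoplus_{\zeta\in\mu_N}H^1_\zeta(\bP^1_F,A).
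\]
The component $u$ at $\zeta=1$ is bijective by \'etale excision. The image of $\varphi^*$ is fixed by $\mu_N$, which permutes the summands simply transitively. Therefore, as endomorphisms of $H$,
\[
\varphi^*=\nu\circ u,\qquad \nu=\sum_{\zeta\in\mu_N}\zeta^* .
\]
It follows that $\nu$ is injective. But $\nu\circ(1-\zeta^*)=0$ for every $\zeta$. Hence $\mu_N$ acts trivially on $H$, and $\nu=N$.
\end{proof}

Suppose that $p>1$, and let $\wp(t)=t^p-t$. This is a $\bZ/p$-covering of $\bA^1_F$ by itself, and it fixes the origin. If $M(F)=M(\bA^1_F)$, the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:AS}
\ker\left(\wp^*:H^1(\bA^1_F,M)\to H^1(\bA^1_F,M)\right)\cong\Hom(\bZ/p,M(F)).
\end{equation}

\subsection{A rigidity theorem}

The next lemma is Suslin's argument, arranged so that it uses traces only for finite \'etale maps. Every abelian \'etale sheaf has those.

\begin{lemma}\label{lem:suslin}
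Let $q:W\to M$ be an epimorphism of abelian sheaves, where $M$ is $\ell$-primary torsion. Suppose that for every $F$ we have
\[
M(F)=M(\bA^1_F),\qquad H^1(\bA^1_F,W)=0,\qquad q\left(W(\bG_{m,F})\right)\subset M(F).
\]
Then $M$ is $0$-constant.
\end{lemma}

\begin{proof}
We first show that $q(W(U))\subset M(F)$ for every nonempty open $U\subset\bA^1_F$. The group $H^1_0(\bA^1_F,W)$ is a quotient of $W(\bG_{m,F})$, so it maps to zero in $H^1_0(\bA^1_F,M)$. Let $x$ be any closed point of $\bA^1_F$; its residue field may be inseparable over $F$. By excision, the map $H^1_x(\bA^1_F,W)\to H^1_x(\bA^1_F,M)$ depends only on the henselization at $x$, regarded as a $k$-algebra. By Lemma~\ref{lem:coordinates} it is therefore isomorphic to the corresponding map at the origin of $\bA^1_{F(x)}$, which is zero. Consequently every element of $q(W(U))$ extends to $\bA^1_F$, and is constant.

Next, let $C$ be a smooth connected affine curve over $F$. Let $w\in W(C)$ and $a=q(w)$, and choose $r$ with $\ell^ra=0$. We claim that $a(x)\in M(F)$ does not depend on $x\in C(F)$.

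Let $\overline C$ be the regular projective model of $C$. It is geometrically integral. Call a section of a very ample line bundle $L$ on $\overline C$ \emph{good} if its divisor is a sum of distinct points of $C(F)$. Since $F$ is separably closed, Bertini's theorem provides good sections whose divisors avoid any given finite set. For a good section $s$ put
\[
\lambda(s)=\sum_{x\in\operatorname{div}(s)}a(x).
\]
Two good sections $s,s'$ of $L$ with disjoint divisors define a finite flat map $f:\overline C\to\bP^1_F$. There is an open $U\subset\bP^1_F$ containing $0$ and $\infty$ such that $f^{-1}(U)$ lies in $C$ and is \'etale over $U$. We may assume that $U$ misses a rational point. The trace of $w$ along $f^{-1}(U)\to U$ lies in $W(U)$, so its image in $M(U)$ is constant. Evaluating at $0$ and $\infty$ gives $\lambda(s)=\lambda(s')$.

Any two good sections can be compared with a third, so $\lambda(s)$ depends only on $L$. Multiplying good sections with disjoint divisors shows that $\lambda$ is additive in $L$. It therefore extends to a homomorphism
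\[
\lambda:\Pic(\overline C)\to M(F)[\ell^r].
\]
For $x\in C(F)$ we have $\lambda(\mathcal O(x))=a(x)$: choose $L$ with $L$ and $L(x)$ very ample, and a good section of $L$ which does not vanish at $x$. The line bundles of degree zero are the $F$-points of a smooth connected commutative algebraic group \cite[\S\S8.2, 8.4, 9.2]{BLR}. Multiplication by $\ell$ on this group is \'etale and surjective, so its group of $F$-points is $\ell$-divisible. Hence $\lambda$ vanishes in degree zero, which proves the claim.

Finally, let $F'$ be a separable closure of $F(t)$. Then $\Spec F'$ is a limit of smooth connected affine $F$-curves. These have $F$-points, so $M(F)\to M(F')$ is injective. Every element of $M(F')$ is the value of some $q(w)$, $w\in W(C)$, at the tautological $F'$-point of such a curve $C$. By the claim for $C_{F'}$, this equals the value at a point of $C(F)$. Thus $M(F)=M(F')$. Every geometric field is obtained from $k$ by finitely many such extensions.
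\end{proof}

\begin{proposition}\label{prop:rigidity}
Let $A$ be acyclic. Then $A_{\tors}$ and the prime-to-$p$ part of $T(A)$ are $0$-constant.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:acyclic}, the sheaves $\overline A$ and $A_{\tors}$ are acyclic. By \eqref{eq:AS}, $A_{\tors}(F)$ has no $p$-torsion. Let $M$ be the $\ell$-primary part of $A_{\tors}$, which is acyclic as well. Lemma~\ref{lem:kummer} with $N=\ell$ shows that $\ell$ acts injectively on the $\ell$-primary group $M(\bG_{m,F})/M(F)$. This group is therefore zero, and Lemma~\ref{lem:suslin} applies with $W=M$.

Now let $M$ be the $\ell$-primary part of $T(A)$, and let $q:A_\bQ\to M$ be the projection. Write a section of $A_\bQ$ over $\bG_{m,F}$ as $b/(\ell^rn)$, with $b\in\overline A(\bG_{m,F})$ and $n$ prime to $\ell$. By Lemma~\ref{lem:kummer} for $\overline A$ and $N=\ell^r$,
\[
\varphi^*b\in\ell^r\,\overline A(\bG_{m,F})+\overline A(F).
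\]
Hence $q(b/(\ell^rn))$ becomes constant after pullback along the covering $\varphi$, and so it is constant. Lemma~\ref{lem:suslin} applies with $W=A_\bQ$.
\end{proof}

\subsection{From fields to local rings}

\begin{lemma}\label{lem:punctual}
Let $c\geq1$, and let $M$ be $(c-1)$-constant. Then $H^i(\bA^c_F,M)=0$ for all $i>0$. If $M(F)=M(\bA^c_F)$ for every $F$, then $M$ is $c$-constant.
\end{lemma}

\begin{proof}
The constant sheaf on $M(k)$ injects into $M$, because nonempty smooth schemes have $k$-points. Let $Q$ be the cokernel. On $\bA^c_F$ the stalks of $Q$ vanish at all non-closed points, so $Q$ is a direct sum of skyscraper sheaves at closed points. These points have separably closed residue fields, so $Q$ has no higher cohomology. Together with (C4), this gives the vanishing statement and an isomorphism
\[
M(\bA^c_F)/M(k)\cong\bigoplus_xQ_x .
\]
Under the additional hypothesis, the stalk of $Q$ at the origin is thus zero. We conclude by Lemma~\ref{lem:coordinates}.
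\end{proof}

\section{Homotopy Sheaves of \'Etale Motivic Spaces}\label{sec:main}

We now prove Theorem~\ref{thm:main}.

\subsection{Reductions}

Smooth $\bar k$-schemes are essentially smooth over $k$, so $X$ defines an invariant presheaf $X_{\bar k}$ on $\Sm_{\bar k}$. It is the limit of the truncated sheaves $(\tau_{\leq m}X)_{\bar k}$. This is clear if $X$ is truncated. Otherwise it follows from \eqref{eq:convergence}, applied over a finite extension of $k$ of finite cohomological dimension. Thus $X_{\bar k}$ is a hypercomplete \'etale motivic space with the same stalks as $X$, and its homotopy sheaves are the restrictions of those of $X$.

By Lemma~\ref{lem:formal}(2), the conclusions of the theorem can be checked over strictly local rings, and these contain $\bar k$. So we may replace $k$ by $\bar k$. By Lemma~\ref{lem:formal}(1), we may also replace $X$ by the connected component of its base point.

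For the rest of this section, $k$ is algebraically closed and $X$ is a pointed, connected, hypercomplete \'etale motivic space. We write $\pi_m=\pi_mX$.

\begin{lemma}\label{lem:rational}
For $m\geq2$, the sheaf $(\pi_m)_\bQ$ is strictly invariant in both the Nisnevich and the \'etale topology.
\end{lemma}

\begin{proof}
Let $S$ be the henselization of a smooth scheme at a point. We have $\pi_m((\tau_{\leq m}X)(S))=H^0(S,\pi_m)$. For $r>m$ there is an exact sequence
\begin{multline*}
H^{r-m}(S,\pi_r)\to\pi_m((\tau_{\leq r}X)(S))\\
\to\pi_m((\tau_{\leq r-1}X)(S))\to H^{r-m+1}(S,\pi_r).
\end{multline*}
The outer groups are torsion by (C1), and only finitely many $r$ matter by \eqref{eq:convergence}. So $\pi_m(X(S))\to H^0(S,\pi_m)$ is a rational isomorphism. In other words, $(\pi_m)_\bQ\cong(\pi_m^{\Nis}X)\otimes\bQ$ as Nisnevich sheaves. Now apply Theorem~\ref{thm:morel}(1) and (C1).
\end{proof}

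The next lemma converts the invariance of $X$ into cohomological information.

\begin{lemma}\label{lem:columns}
Let $U=\bA^c_R$, and let $\widetilde\pi_m(U)$ be the kernel of the restriction $\pi_m(U)\to\pi_m(R)$ to the zero section.
\begin{enumerate}
\item If $U=\bA^1_F$, then for every $m\geq2$ we have $H^1(U,\pi_m)=0$, and there is a pointed bijection
\[
\widetilde\pi_{m-1}(U)\cong H^2(U,\pi_m).
\]
It commutes with pullback along $F$-endomorphisms of $U$ which fix the origin.
\item Suppose that $H^i(U,\pi_r)=0$ for all $i,r\geq2$. Then $\widetilde\pi_{m-1}(U)$ and $H^1(U,\pi_m)$ are trivial for every $m\geq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a pointed sheaf $Z$, let $\widetilde\Gamma(Z)$ be the fiber of $Z(U)\to Z(R)$. The functor $\widetilde\Gamma$ preserves fiber sequences, and $\widetilde\Gamma(X)$ is contractible. Hence
\[
\widetilde\Gamma(\tau_{\geq m}X)\simeq\Omega\,\widetilde\Gamma(\tau_{\leq m-1}X).
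\]
The right hand side is $(m-2)$-truncated, and its homotopy in degree $m-2$ is $\widetilde\pi_{m-1}(U)$.

Put $Y_m=(\tau_{\geq m}X)(U)$. The space $(\tau_{\geq m}X)(R)$ is $(m-1)$-connected, and it is a retract of $Y_m$. So $\widetilde\Gamma(\tau_{\geq m}X)\to Y_m$ is bijective on homotopy in degrees $\leq m-1$. We obtain
\begin{equation}\label{eq:columns}
\pi_{m-1}(Y_m)=0,\qquad\pi_{m-2}(Y_m)\cong\widetilde\pi_{m-1}(U)\qquad(m\geq2).
\end{equation}
We compare these with cohomology by means of the map $Y_m\to K(\pi_m,m)(U)$, whose fiber over the base point is $Y_{m+1}$.

In case (1), no abelian sheaf on $U$ has cohomology above degree two. By obstruction theory and \eqref{eq:convergence}, every fiber of this map is nonempty and $(m-2)$-connected. So $\pi_{m-2}(Y_m)\to H^2(U,\pi_m)$ is bijective and $\pi_{m-1}(Y_m)\to H^1(U,\pi_m)$ is surjective. All these maps are natural, and (1) follows from \eqref{eq:columns}.

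In case (2), each $K(\pi_r,r)(U)$ with $r\geq2$ is $(r-2)$-connected. Climbing the Postnikov tower, we see that each $Y_m$ with $m\geq 2$ is $(m-2)$-connected. The assertion follows from \eqref{eq:columns} and the exact sequence
\[
\pi_{m-1}(Y_m)\to H^1(U,\pi_m)\to\pi_{m-2}(Y_{m+1}).\qedhere
\]
\end{proof}

\subsection{The higher homotopy sheaves}

\begin{proposition}\label{prop:fields}
For $m\geq2$, the sheaves $T(\pi_m)$ and $(\pi_m)_{\tors}$ are $0$-constant.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:rational} and~\ref{lem:columns}(1), the sheaf $\pi_m$ satisfies the hypotheses of Lemma~\ref{lem:acyclic}. So $\overline{\pi_m}$ is acyclic, and the sections of $T(\pi_m)=T(\overline{\pi_m})$ over $\bA^1_F$ are constant. By Proposition~\ref{prop:rigidity}, the prime-to-$p$ part of $T(\pi_m)$ is $0$-constant.

The sequences \eqref{eq:devissage}, together with (C2) and Lemmas~\ref{lem:rational} and~\ref{lem:columns}(1), give bijections
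\begin{equation}\label{eq:key}
H^1(\bA^1_F,T(\pi_m))\cong H^2(\bA^1_F,\overline{\pi_m})\cong H^2(\bA^1_F,\pi_m)\cong\widetilde\pi_{m-1}(\bA^1_F).
\end{equation}
Suppose that $p>1$. These bijections commute with $\wp^*$. On the last term $\wp^*$ is injective, because $\pi_{m-1}$ is a sheaf and $\wp$ is a covering. So it is injective on the first term. By \eqref{eq:AS}, the group $T(\pi_m)(F)$ has no $p$-torsion. Thus $T(\pi_m)$ is $0$-constant in every characteristic.

By Lemma~\ref{lem:punctual}, the first term of \eqref{eq:key} now vanishes, for every $m\geq2$. Hence so does the last. Combined with Lemma~\ref{lem:columns}(1), this shows that $\pi_m$ is acyclic for every $m\geq 2$. Proposition~\ref{prop:rigidity} then shows that $(\pi_m)_{\tors}$ is $0$-constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and (3)]
We show by induction on $c$ that $(\pi_m)_{\tors}$ and $T(\pi_m)$ are $c$-constant for all $m\geq2$ at once. The case $c=0$ is Proposition~\ref{prop:fields}.

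Let $c\geq1$ and $U=\bA^c_F$. By the inductive hypothesis and Lemmas~\ref{lem:punctual} and~\ref{lem:rational}, the sheaves $(\pi_m)_{\tors}$, $T(\pi_m)$ and $(\pi_m)_\bQ$ have no higher cohomology on $U$. By \eqref{eq:devissage}, $H^i(U,\pi_m)=0$ for all $i,m\geq2$. Lemma~\ref{lem:columns}(2) gives
\[
\pi_m(F)=\pi_m(U),\qquad H^1(U,\pi_m)=0 .
\]
By the first equality, the sections of $(\pi_m)_{\tors}$ over $U$ are constant. By the second, $H^1(U,\overline{\pi_m})=0$. So the sections of $T(\pi_m)$ over $U$ lift to $(\pi_m)_\bQ$, and they are constant too. Lemma~\ref{lem:punctual} completes the induction.

Thus $(\pi_m)_{\tors}$ and $T(\pi_m)$ are constant sheaves without $p$-torsion, which is (3). They are strictly invariant by (C4). Part (2) follows from Lemma~\ref{lem:rational} and \eqref{eq:devissage}.
\end{proof}

\subsection{The fundamental sheaf}

The arguments above have no direct analogue for the nonabelian sheaf $G=\pi_1$. We use instead its action on the higher homotopy sheaves.

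\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
By part (2), the hypothesis of Lemma~\ref{lem:columns}(2) holds for $U=\bA^1_R$. Hence $G(R)=G(\bA^1_R)$ for every $R$, and $G$ is invariant. By Lemma~\ref{lem:formal}(2), it remains to prove that every $G$-torsor $P$ on $U=\bA^1_R$ is trivial. We argue by induction on $\dim R$.

Regard $P$ as a section of $\B G=\tau_{\leq1}X$. The space $X(U)\simeq X(R)$ is connected, so $P$ is trivial as soon as it lifts to $X(U)$. By obstruction theory and \eqref{eq:convergence}, it suffices to show that
\begin{equation}\label{eq:obstruction}
H^i(U,\pi_m^P)=0\qquad\text{for all }i\geq3\text{ and }m\geq2 .
\end{equation}
If $\dim R=0$, this is (C2).

Suppose that $\dim R\geq1$. Let $S^\circ$ be the punctured spectrum of $R$, and let $j:\bA^1_{S^\circ}\to U$ be the inclusion. We claim that $j^*P$ is trivial. Choose a trivialization $e$ of $P$ along the zero section. Consider the sheaf on the small \'etale site of $S^\circ$ which sends $S'$ to the set of sections of $P$ over $\bA^1_{S'}$ that extend $e$. It has at most one section over each $S'$, since $G$ is invariant. The strict henselizations of $S^\circ$ have dimension less than $\dim R$. By induction, $P$ has a section over the affine line on each of them, and we can translate this section so that it extends $e$. So the stalks of our sheaf are nonempty, and it is the final sheaf. This proves the claim.

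Let $A$ be one of the sheaves $(\pi_m)_{\tors}$, $T(\pi_m)$, $(\pi_m)_\bQ$, restricted to the small \'etale site of $U$. By the claim, $j^*A^P\cong j^*A$. Suppose that
\begin{equation}\label{eq:hartogs}
A\longrightarrow j_*j^*A\quad\text{is an isomorphism.}
\end{equation}
This condition is \'etale local, so it then holds for $A^P$ as well. It follows that $A^P\cong A$. Since $A$ is strictly invariant, $A^P$ then has no higher cohomology on $U$.

Condition \eqref{eq:hartogs} holds for the constant sheaves $(\pi_m)_{\tors}$ and $T(\pi_m)$, because $U$ is normal and $j$ has dense image. Twisting \eqref{eq:devissage} by $P$, we get
\[
H^i(U,\pi_m^P)\cong H^i(U,(\pi_m)_\bQ^P)\qquad(i\geq2).
\]
If $\dim R=1$, then $U$ has dimension two, and the right hand side vanishes for $i\geq3$ by (C1). If $\dim R\geq2$, then the complement of $\bA^1_{S^\circ}$ in $U$ has codimension at least two. In this case \eqref{eq:hartogs} holds for $(\pi_m)_\bQ$, by Lemma~\ref{lem:rational}, Theorem~\ref{thm:morel}(3) and passage to the limit. So the right hand side vanishes again. This proves \eqref{eq:obstruction}.
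\end{proof}

\section{Applications and a Counterexample}\label{sec:applications}

We return to a perfect field $k$.

\subsection{Postnikov towers and connectivity}

\begin{proof}[Proof of Theorem~\ref{thm:postnikov}]
In (1), the conditions are necessary by Theorem~\ref{thm:main}. If they hold, then each $\tau_{\leq m}X$ is invariant, by induction and Lemma~\ref{lem:formal}(3). Hence so is their limit $X$, and so are the fibers $\tau_{\geq m}X$.

For (2), the image of $X\to\LL X$ is hypercomplete, and it is invariant by Lemma~\ref{lem:formal}(1). By the universal property it is all of $\LL X$, so $\LL X$ is connected. By (1), the sheaf $\tau_{\geq n+1}\LL X$ is invariant. If $X$ is $n$-connected, then $X\to\LL X$ lifts to $\tau_{\geq n+1}\LL X$. The universal property exhibits $\LL X$ as a retract of this $n$-connected sheaf.
\end{proof}

\subsection{Strong and strict invariance}

\begin{theorem}\label{thm:strong-strict}
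Let $A$ be a strongly invariant abelian \'etale sheaf over a perfect field. Then $A[1/p]$ is strictly invariant. The sheaf $A$ itself is strictly invariant if and only if $A=A[1/p]$.
\end{theorem}

\begin{proof}
We may assume that $k$ is algebraically closed. The sheaf $A_\bQ$ is strictly invariant by (C1) and Theorem~\ref{thm:morel}(2). Let $T'$ be the prime-to-$p$ part of $T(A)$. By Proposition~\ref{prop:rigidity}, the sheaves $A_{\tors}$ and $T'$ are $0$-constant.

The sheaf $A_{\tors}$ is invariant, so it is constant by Lemma~\ref{lem:punctual} and induction. It follows that $H^1(\bA^c_F,\overline A)=0$ for all $c$. So the sections of $T'$ over $\bA^c_F$ lift to $A_\bQ$ and are constant. By Lemma~\ref{lem:punctual}, $T'$ is constant too. The sequences \eqref{eq:devissage} express $A[1/p]$ in terms of $A_{\tors}$, $A_\bQ$ and $T'$, so it is strictly invariant.

Conversely, if $A$ is strictly invariant, apply Theorem~\ref{thm:main}(3) to $K(A,2)$. Then $A_{\tors}$ and $T(A)$ have no $p$-torsion, so $p$ is invertible on $A$ by \eqref{eq:devissage}.
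\end{proof}

\subsection{Deloopings and fiber sequences}

\begin{proof}[Proof of Theorem~\ref{thm:deloop}]
By Theorem~\ref{thm:main}, the abelian sheaf $\pi_1M$ is strongly invariant, and $\pi_mM$ is strictly invariant for $m\geq2$. By Theorem~\ref{thm:postnikov}(1), $\B M$ is therefore invariant if and only if $\pi_0M$ is strongly invariant and $\pi_1M$ is strictly invariant. In the $\mathcal E_\infty$ case, all $\B^nM$ are invariant if and only if $\pi_0M$ and $\pi_1M$ are both strictly invariant. Now apply Theorem~\ref{thm:strong-strict}.
\end{proof}

\begin{example}\label{ex:gm}
Let $p>1$ and $M=\B\bG_m$. This grouplike $\mathcal E_\infty$-monoid is invariant, since units and Picard groups of smooth schemes are. The sheaf $\pi_0M$ is trivial. But $\pi_1M=\bG_m$ is not $p$-divisible in the \'etale topology, so $\B M$ is not invariant.
\end{example}

\begin{corollary}
Let $k$ have characteristic zero and finite virtual cohomological dimension. Let $X\to Y\to Z$ be a fiber sequence of pointed hypercomplete sheaves, where $Z$ is connected and $\pi_1Z$ is strongly invariant. Then $\LL X\to\LL Y\to\LL Z$ is a fiber sequence.
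\end{corollary}

\begin{proof}
Internal mapping objects with invariant target are invariant, so $\LL$ preserves finite products. Hence $M=\LL\Omega Z$ is a group object which acts on $\LL X$. The map $\Omega Z\to M$ is an effective epimorphism, as in the proof of Theorem~\ref{thm:postnikov}(2), and $\Omega Z\to\pi_1Z$ factors through it. So $\pi_0M=\pi_1Z$, and $\B M$ is invariant by Theorem~\ref{thm:deloop}.

Let $Y'$ be the homotopy quotient of $\LL X$ by $M$. There is a fiber sequence $\LL X\to Y'\to\B M$, so $Y'$ is invariant by Lemma~\ref{lem:formal}(3). The maps $Y\to Y'$ and $Z\to\B M$ are geometric realizations of maps of bar constructions which $\LL$ inverts in each degree. Therefore $Y'\simeq\LL Y$ and $\B M\simeq\LL Z$.
\end{proof}

\subsection{Sheaves which are not hypercomplete}\label{subsec:counter}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $K$ be a finite CW complex. Put $X(U)=\Map(\pi_0U,K)$, where $\pi_0U$ is the set of connected components of $U$. This presheaf is invariant, and it has the same sheafification as the constant presheaf $K$. We show that it is already an \'etale sheaf. By \cite[Theorem B.7.6.1]{sag}, it suffices to check Nisnevich descent and descent for finite Galois coverings.

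Clearly $X$ takes finite disjoint unions to products. Consider a Nisnevich square over a connected smooth scheme $S$, given by an open $U\subset S$ and an \'etale map $V\to S$. If $U$ is empty, then $V\cong S$. Otherwise $U\to S$ and $U\times_SV\to V$ are dense open immersions of smooth schemes, hence bijective on $\pi_0$. In both cases $X$ takes the square to a pullback.

Let $S'\to S$ be a torsor under a finite group $\Gamma$, with $S$ connected. Then $\pi_0S'=\Gamma/\Gamma_0$ for a subgroup $\Gamma_0$. The descent map $X(S)\to X(S')^{h\Gamma}$ is the inclusion of the constant maps
\[
K\longrightarrow\Map(B\Gamma_0,K).
\]
This is an equivalence by Miller's theorem \cite{miller}. So $X$ is an \'etale motivic space.

Now suppose that $k$ has characteristic $p>0$, and take $K$ connected with fundamental group $\bZ/p$. Then $\pi_1X$ is the constant sheaf $\bZ/p$. The Artin--Schreier torsor on $\bA^1_k$ is not pulled back from $k$, so this sheaf is not strongly invariant.
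\end{proof}

\end{document}
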